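# An almost square-root error term in the prime geodesic theorem for typical hyperbolic surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** The error term in the prime geodesic theorem is conjectured to be $O(x^{1/2+\varepsilon})$. The best known exponents are $3/4$ in general and about $0.69$ for congruence groups over $\mathbb Q$. We prove that, for every $\varepsilon>0$, the exponent $1/2+\varepsilon$ holds for almost every closed hyperbolic surface whose systole is large enough in terms of $\varepsilon$. It also holds for a Weil–Petersson random surface with probability tending to one as the genus grows. The same bound holds in the Chebotarev geodesic theorem, for all finite covers at once.

## 1. Introduction

Let $X$ be a closed oriented hyperbolic surface. Let $\gamma$ run over its oriented closed geodesics, primitive or not. Write $\ell_\gamma$ for the length of $\gamma$ and $\Lambda(\gamma)$ for the length of the underlying primitive geodesic. Put
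$$\Psi_X(x)=\sum_{e^{\ell_\gamma}\le x}\Lambda(\gamma),\qquad M_X(x)=\sum_{1/2<s_j\le1}\frac{x^{s_j}}{s_j},$$
where $s_j(1-s_j)$ are the Laplace eigenvalues below $1/4$. It is expected that
$$\Psi_X(x)=M_X(x)+O(x^{1/2+\varepsilon});$$
see, for example, [Ru]. No exponent below $1/2$ is possible, because the Selberg zeta function has zeros on the critical line.

### Previous results

The trace formula gives the exponent $3/4$ (Selberg, Huber [Hu], Hejhal [He], Randol [Ra]). To my knowledge, this exponent has not been lowered for any non-arithmetic surface.

For the modular group, the exponent was lowered to $35/48$ by Iwaniec [Iw], $7/10$ by Luo and Sarnak [LS], $71/102$ by Cai [Ca], and $25/36$ by Soundararajan and Young [SY]. Acosta Reche [A1, A2] extended $25/36$, in Chebotarev form, to all congruence subgroups of indefinite quaternion algebras over $\mathbb Q$. He then improved it to $0.69359\ldots$ [A3]. Kaneko [Ka] obtained $9/13$ for the modular group.

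Both [A3] and [Ka] note that the recently announced zero-free half-plane $\operatorname{Re}s>7/8$ for Dirichlet $L$-functions gives $29/42=0.6904\ldots$. Even under the generalized Riemann hypothesis, these methods stop at $2/3$.

In square mean over $x$, the known exponents are $2/3$ in general [CG] and $7/12$ for the modular group [BBHM]. For surfaces of large genus, Wu and Xue [WX] made the bound with exponent $3/4$ uniform in the genus. Rudnick [Ru] studied fluctuations of the count in the large genus limit.

### New results

Let $\varphi$ be a class function on a finite quotient $G$ of $\pi_1(X)$. Define $\Psi_X(x;\varphi)$ by inserting the weight $\varphi(\gamma)$ in $\Psi_X$, and put
$$M_X(x;\varphi)=\sum_{\rho\in\widehat G}\langle\varphi,\operatorname{tr}\rho\rangle\sum_{1/2<s_j(\rho)\le1}\frac{x^{s_j(\rho)}}{s_j(\rho)}.$$
Here the $s_j(\rho)$ correspond to the small eigenvalues of the Laplacian twisted by $\rho$. The leading term is $\langle\varphi,1\rangle x$.

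Call $X=\Gamma\backslash\mathbb H$ **$R$-tame** if its systole is at least $1/R$ and, for each $p\in\mathbb H$, the elements of $\Gamma$ that move $p$ by at most $R$ generate a cyclic (possibly trivial) group. Every surface with systole greater than $R\ge1$ is $R$-tame. Let $\mathcal T_g$ be Teichmüller space, with its Lebesgue measure class.

**Theorem 1.** *There is an absolute constant $C$ with the following property. For all $g\ge2$ and $R\ge1$, almost every $R$-tame $X\in\mathcal T_g$ satisfies*
$$\Psi_X(x;\varphi)=M_X(x;\varphi)+O_{X,\varphi}\big(x^{1/2+CR^{-1/4}}\big)\qquad(x\ge1)$$
*for every class function $\varphi$ on every finite quotient of $\pi_1(X)$.*

**Corollary 2.** *There is an absolute constant $C'$ such that a Weil–Petersson random surface $X$ of genus $g$ satisfies*
$$\Psi_X(x)=x+O_X\big(x^{1/2+C'(\log g)^{-1/4}}\big)\qquad(x\ge 1)$$
*with probability tending to $1$ as $g\to\infty$.*

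These estimates hold for all $x$ on a fixed surface. They appear to give the first finite-area surfaces for which an exponent below $2/3$ is known.

They do not prove the full conjecture for any one surface, since the exponent approaches $1/2$ only as $R\to\infty$. Nor do they apply to a prescribed surface. For instance, Theorem 1 covers almost every small deformation of the principal congruence surfaces of large level in [A2], but not those surfaces themselves.

The main new ingredient is that the derivative of the length function, even when known only to low precision, nearly determines the geodesic. Let $C_0$ be a large absolute constant, fixed in §3. For an integer $m\ge2$, consider the following condition.

> **(H$_m$)** The systole of $X$ is at least $s:=e^{-m^2}$. For each $p\in\mathbb H$, the elements of $\Gamma$ that move $p$ by at most $C_0m^4$ generate a cyclic group.

**Theorem 3.** *Let $X$ range over a compact subset of $\mathcal T_g$ on which (H$_m$) holds. Uniformly in $X$ and $L\ge 2$, the number of pairs $(\gamma,\gamma')$ with*
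$$|\ell_\gamma-L|\le1,\qquad|\ell_{\gamma'}-L|\le1,\qquad\|d\ell_\gamma-d\ell_{\gamma'}\|\le Le^{-L/m}$$
*is $O(e^{(1+6/m)L})$. Here $d\ell_\gamma\in T_X^*\mathcal T_g$, with the norm defined in §2.*

The diagonal alone contributes about $e^L/L$ pairs.

### Method

We must bound $\sum_{\ell_\gamma\approx L}e^{\mathrm it\ell_\gamma}$ by roughly $e^{L/2}$. For $|t|\le e^{3L/m}$, the trace formula does this. For larger $t$, we average the square of the sum over $\mathcal T_g$. Only pairs with $d\ell_\gamma\approx d\ell_{\gamma'}$ survive, and Theorem 3 counts them.

To prove Theorem 3, we cut each geodesic into $m$ pieces and reduce to a moment bound for an oscillatory matrix. That moment counts approximate relations among Poincaré series of rational quadratic differentials. On a tame surface, such a relation forces the poles to pair up. The pairing halves the number of free variables and gives square-root cancellation.

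Seeking such a matrix bound for generic parameters is in the spirit of Tsujii [Ts]. The induction in §5 uses the broad/narrow idea of Bourgain and Guth [BG], and Lemma 6 is a simple relative of an inequality of Pisier [Pi].

## 2. Preliminaries

Fix $m\ge2$ and put
$$n=2m,\qquad k=2^{(m+2)(n+1)+1},\qquad K=\lceil\exp(C_1m^3)\rceil .$$
The absolute constant $C_1$ is chosen in §3, before $C_0$. We write $A\lesssim B$ if $A\le e^{cm^2}B$, with $c$ absolute and independent of $C_0$ and $C_1$. Thus $n,k,1/s\lesssim1$. The open hyperbolic ball of radius $r$ about $p$ is $N(p,r)$.

**Poincaré series.** We regard integrable functions $\psi$ on $\mathbb H$ as quadratic differentials. A Möbius map $\alpha$ acts by $\alpha_*\psi=(\psi\circ\alpha^{-1})\,((\alpha^{-1})')^2$. This action preserves the $L^1$ norm with respect to Euclidean area. Put
$$\Theta\psi=\sum_{\gamma\in\Gamma}\gamma_*\psi,\qquad\|\Theta\psi\|=\int_{\Gamma\backslash\mathbb H}|\Theta\psi|\le\int_{\mathbb H}|\psi|.$$
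Let $Q$ be the space of holomorphic quadratic differentials on $X$, viewed as a real vector space with this norm.

For real $x$, set
$$q_x(z)=\frac1{z-x}-\frac{1-x}{z}-\frac{x}{z-1}=\frac{x(x-1)}{z(z-1)(z-x)},\qquad V(x)=\Theta q_x\in Q.$$
We have
$$\int_{\mathbb H}|q_x-q_y|\ll|x-y|\log\frac{10}{|x-y|}\qquad(x,y\in[0,3]),\tag{1}$$
$$\int_{\mathbb H\setminus N(\mathrm i,r)}|q_x|\ll e^{-r/5}\qquad(x\in[0,1]).\tag{2}$$
For (1), use $q_x-q_y=(x-y)\big(\frac1{(z-x)(z-y)}-\frac1{z(z-1)}\big)$. For (2), note that for large $r$ the ball contains $\{|z|\le T,\ \operatorname{Im}z\ge1/T\}$ with $T=e^{r/4}$. The complement of this set contributes $O(T^{-1}\log T)$. Since $q_0=0$, (1) also gives $\|V(x)\|\ll1$ on $[0,3]$.

**Deformations.** We use the following classical facts [Ah, Chapters V–VI]. Let $\mu$ be a bounded $\Gamma$-invariant Beltrami coefficient. Let $f_t$ be the quasiconformal self-map of $\mathbb H$ with dilatation $t\mu$ that fixes $0,1,\infty$. The groups $f_t\Gamma f_t^{-1}$ form a path in $\mathcal T_g$, and every tangent vector at $X$ arises in this way. The pairing
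$$\langle q,\mu\rangle=-\frac4\pi\operatorname{Re}\int_Xq\mu$$
identifies $Q$ with $T^*_X\mathcal T_g$. The Ahlfors–Bers formula reads $2\,\partial_tf_t(x)|_{t=0}=\langle V(x),\mu\rangle$.

We call a derivative at $t=0$, viewed as an element of $Q$, a *variation*. The variation of $\log|f_t(x)-f_t(y)|^2$ is
$$B(x,y)=\frac{V(x)-V(y)}{x-y}.$$

In the disc model $\mathbb D$, with $f_t$ conjugated by the Cayley map, let $B^\circ(x,y)$ be the variation of the same expression for distinct $x,y\in S^1$. Apply (1) on each of the three arcs between the three normalized points, which are permuted by a Möbius map. This gives
$$\|B^\circ(x,y)-B^\circ(x',y')\|\ll_c\eta\log(10/\eta)\tag{3}$$
whenever $|x-y|,|x'-y'|\ge c$ and $|x-x'|,|y-y'|\le\eta\le1$.

Every Möbius map satisfies
$$|\alpha x-\alpha y|^2=|\alpha'(x)|\,|\alpha'(y)|\,|x-y|^2.\tag{4}$$
Changing the model or the normalization composes $f_t$ with Möbius maps. Hence, for any orientation-preserving isometry $\iota:\mathbb D\to\mathbb H$, there is a $Q$-valued function $b$ such that
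$$B^\circ(x,y)=B(\iota x,\iota y)+b(x)+b(y).\tag{5}$$
Here $B$ is formed using the uniformization given by $\iota$.

In §§3–5, $X$ satisfies (H$_m$) and its uniformization $\Gamma\backslash\mathbb H$ is arbitrary.

## 3. Poles must pair up

For $1\le i\le n$, let $a_i\in\mathbb R$, $h_i>0$ and $b_i\in\mathbb R$, with $1/(9k)\le|b_i|\le1$. For $v\in[0,1]$, put
$$\omega_{i,v}(z)=\frac{b_i}{h_i^2}\,q_v\Big(\frac{z-a_i}{h_i}\Big)=\frac{b_i}{h_i}\Big(\frac1{z-a_i-h_iv}-\frac{1-v}{z-a_i}-\frac{v}{z-a_i-h_i}\Big).$$

**Lemma 4.** *Let $\mathcal A\subset Q$ be an affine subspace of dimension at most $n$. Partition $[0,1)^n$ into $K^n$ cubes of side $1/K$. At most $K^{m+1}$ of these cubes contain a point $v$ with*
$$\operatorname{dist}\Big(\sum_i\Theta\omega_{i,v_i},\ \mathcal A\Big)\le 2/K.$$

*Proof.* Put $\epsilon=(\log K)/K$. Let $Z$ be the set of lower corners of the cubes in question, and assume it is nonempty.

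**Step 1: removing $\mathcal A$.** By (1), for each $v\in Z$ we can choose $w(v)\in\mathcal A$ with $\|\sum_i\Theta\omega_{i,v_i}-w(v)\|\lesssim\epsilon$.

Choose $v^0,\dots,v^d\in Z$, with $d\le n$, so that the $w(v^l)$ span a simplex of maximal volume in the affine hull of $w(Z)$. By Cramer's rule, each $w(v)$ equals $\sum_lt_lw(v^l)$ with $|t_l|\le1$.

Fix $v\in Z$ and set
$$u_i=a_i+h_iv_i,\qquad\psi_i=\omega_{i,v_i}-\sum_lt_l\,\omega_{i,v_i^l}.$$
Then
$$\Big\|\sum_i\Theta\psi_i\Big\|\lesssim\epsilon.\tag{6}$$
Each $\psi_i$ is rational, real on $\mathbb R$ and integrable on $\mathbb C$. As a quadratic differential on the sphere, it has poles only at $u_i$ and in the set
$$E_i=\{\infty,\ a_i,\ a_i+h_i\}\cup\{a_i+h_iv_i^l:0\le l\le d\}.$$
The set $E_i$ does not depend on $v$.

**Step 2: passing to a cyclic group.** Let $p_j=a_j+\mathrm ih_j$. By (2), there is $r\ll\log K$ such that each $\psi_j$ has $L^1$ mass at most $(n+2)/K$ outside $N(p_j,r)$. We take $C_0$ large enough in terms of $C_1$ that $4nr\le C_0m^4$.

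Join two indices if the images of their balls in $X$ meet. Fix $i$, and let $\mathcal C$ be its connected component in the resulting graph. For $j\in\mathcal C$, choose $\alpha_j\in\Gamma$ with $\alpha_jN(p_j,r)\subset N(p_i,2nr)$, taking $\alpha_i=1$.

Let $\Gamma_i$ be generated by the elements of $\Gamma$ that move $p_i$ by at most $4nr$. It is cyclic by (H$_m$). None of these choices depends on $v$. We claim that
$$\Omega=\sum_{\gamma\in\Gamma_i}\sum_{j\in\mathcal C}(\gamma\alpha_j)_*\psi_j\qquad\text{satisfies}\qquad\int_{\Gamma_i\backslash\mathbb H}|\Omega|\lesssim\epsilon.\tag{7}$$

To prove this, truncate each $\psi_j$ to $N(p_j,r)$. The bound (6) remains true. Different components now have disjoint supports in $X$, so the bound also holds for the sum over $\mathcal C$ alone.

Moving the truncated differentials by the $\alpha_j$ does not change their Poincaré series, and puts their supports in $N(p_i,2nr)$. Every element of $\Gamma$ that maps this ball to a ball meeting it lies in $\Gamma_i$. So the $\Gamma$-series and the $\Gamma_i$-series have the same $L^1$ norm on their respective quotients. Restoring the tails proves (7).

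**Step 3: no pole is isolated.** If $\Gamma_i\ne1$, let $\zeta_\pm$ be its fixed points and put
$$\theta(z)=\log|z-\zeta_+|-\log|z-\zeta_-|,$$
omitting a term whose fixed point is $\infty$. Each nontrivial element of $\Gamma_i$ shifts $\theta$ by a constant of absolute value at least $s$.

Let $\eta=A\epsilon h_i$ and $\eta'=(1+5/s)\eta$, where $A\ge1$ will be chosen shortly. We claim that $u_i$ lies within $\eta'$ of one of the following:

* **(a)** a fixed point $\zeta_\pm$, or a point of $\Gamma_i\alpha_jE_j$ for some $j\in\mathcal C$;
* **(b)** a point of $\Gamma_i\alpha_ju_j$ for some $j\in\mathcal C\setminus\{i\}$.

Suppose not, and let $U$ be the Euclidean disc of radius $\eta$ about $u_i$. The $\Gamma_i$-translates of $U$ are disjoint, because $\theta$ varies by at most $4s/5$ on $U$. So the series for $\Omega$ converges in $L^1(U)$.

All its terms except $\psi_i$ are holomorphic on $U$. The only pole of $\psi_i$ in $U$ is $u_i$, with residue $b_i/h_i$. Applying the residue theorem on circles about $u_i$, and using reflection symmetry, we get
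$$\int_{\Gamma_i\backslash\mathbb H}|\Omega|\ge\frac12\int_U|\Omega|\ge\frac{\pi\eta|b_i|}{h_i}\ge\frac{\pi A\epsilon}{9k}.$$
This contradicts (7) for a suitable $A\lesssim1$, which proves the claim. We now have $h_i/K\le\eta'\lesssim\epsilon h_i$, and $\eta'\le h_i$ if $C_1$ is large.

**Step 4: counting.** Consider one $\Gamma_i$-orbit. Remove the $\eta'$-neighbourhoods of $\zeta_\pm$ from $[a_i-h_i,a_i+2h_i]$. What remains is a union of $O(\log K)$ intervals, each no longer than its distance to the fixed points. On each interval $\theta$ varies by at most $2$, so the interval contains at most $1+2/s$ points of the orbit.

Therefore only $\lesssim(\log K)^2$ grid values of $v_i$ put $u_i$ within $\eta'$ of this orbit or of $\zeta_\pm$. The same bound is immediate if $\Gamma_i=1$.

Case (a) involves $\lesssim1$ orbits, all independent of $v$. It therefore leaves $\lesssim(\log K)^2$ possibilities for $v_i$. Case (b) leaves $\lesssim(\log K)^2$ possibilities once $j$ and $v_j$ are known.

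To each $v\in Z$, attach a partially defined map $\sigma$ on $\{1,\dots,n\}$. Leave $\sigma(i)$ undefined if (a) holds. Otherwise set $\sigma(i)=j$, for some $j$ as in (b). There are at most $n^n$ such maps.

The cycles of $\sigma$ are disjoint and have length at least $2$, so there are at most $m$ of them. Choose one coordinate on each cycle freely. The remaining coordinates can then be chosen one after another, each in $\lesssim(\log K)^2$ ways. Hence
$$|Z|\le K^m\,e^{O(m^3)}(\log K)^{2n}\le K^{m+1}$$
if $C_1$ is a large enough absolute constant. ∎

## 4. Counting cycles

Let $0<\delta<1/2$, and let $\mathcal X\subset[0,1)$ and $\mathcal Y\subset[2,3)$ be $\delta$-separated sets. Let $I\subset[0,1)$ and $J\subset[2,3)$ be half-open intervals with $\Delta:=|I||J|\ge\delta$.

Indices are taken modulo $n$. Put $l_i=|I|$ for odd $i$ and $l_i=|J|$ for even $i$. A *broad cycle* is a tuple $u=(u_1,\dots,u_n)$ such that $u_i\in\mathcal X\cap I$ for odd $i$, $u_i\in\mathcal Y\cap J$ for even $i$, and $|u_{i+2}-u_i|\ge l_i/k$ for all $i$. Put
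$$\Phi(u)=\sum_i(-1)^iB(u_i,u_{i+1}).$$

**Proposition 5.** *The number of broad cycles with $\|\Phi(u)\|\le\delta$ is $O_m(\delta^{-m-2})$.*

*Proof.* Call these cycles *solutions*. Implied constants may depend on $m$. Put $\lambda=\log(10/\delta)$. Collecting terms gives
$$\Phi(u)=\sum_ic_i(u)V(u_i),\qquad c_i(u)=\frac{(-1)^i(u_{i+1}-u_{i-1})}{(u_i-u_{i+1})(u_i-u_{i-1})}.$$
For a broad cycle, $l_{i+1}/(9k)\le|c_i(u)|\le l_{i+1}$.

For $\kappa=1,K^{-1},K^{-2},\dots$, partition $(I\times J)^m$ into boxes $\prod_i[a_i,a_i+h_i)$ with $h_i=\kappa l_i$. Suppose that $\kappa\Delta\ge\delta$, and take a box containing a solution $u^*$. Write $c_i^*=c_i(u^*)$ and $V_i^*=V(u_i^*)$. Then
$$\Phi(u)=\sum_ic_i(u)V_i^*+\sum_ic_i^*\big(V(u_i)-V_i^*\big)+\sum_i\big(c_i(u)-c_i^*\big)\big(V(u_i)-V_i^*\big).$$
We estimate the three sums for $u$ in the box.

The first sum equals
$$G(u)=\sum_i(-1)^i\frac{V_i^*-V_{i+1}^*}{u_i-u_{i+1}}.$$
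Its only possibly nonzero second derivatives are $\partial_i\partial_{i+1}G=O(1)$ and
$$\partial_i^2G=2(-1)^i\Big(\frac{V_i^*-V_{i+1}^*}{(u_i-u_{i+1})^3}-\frac{V_i^*-V_{i-1}^*}{(u_i-u_{i-1})^3}\Big)=O(l_{i+1}\lambda),$$
where we used (1). So $G$ is affine on the box up to an error $O(\kappa^2\Delta\lambda)$.

For the second sum, write $u_i=a_i+h_iv_i$ and take $b_i=c_i^*/l_{i+1}$ in §3. Then
$$c_i^*\big(V(u_i)-(1-v_i)V(a_i)-v_iV(a_i+h_i)\big)=\kappa\Delta\,\Theta\omega_{i,v_i}.$$

In the third sum, $c_i(u)-c_i^*=O(\kappa l_{i+1})$ and $\|V(u_i)-V_i^*\|=O(\kappa l_i\lambda)$. So this sum is $O(\kappa^2\Delta\lambda)$.

Altogether,
$$\frac{\Phi(u)}{\kappa\Delta}=\sum_i\Theta\omega_{i,v_i}+(\text{an affine function of }v)+O(\kappa\lambda).$$
Lemma 4 therefore applies whenever $K\delta/\Delta\le\kappa\le c/\lambda$, for a small $c=c(m)>0$. At these scales, at most $K^{m+1}$ of the $K^n$ children of any box contain solutions. The initial scales $\kappa>c/\lambda$ cost a total factor $O(\lambda^n)$.

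Stop at the scale with $\delta/\Delta\le\kappa<K\delta/\Delta$. There are then $O(\lambda^n\kappa^{-m-1})$ occupied boxes. Since $\kappa l_i\ge\delta$, each contains $O(\kappa^n\Delta^m\delta^{-n})$ tuples. So the number of solutions is
$$\ll\lambda^n\kappa^{m-1}\Delta^m\delta^{-2m}\ll\lambda^n\Delta\,\delta^{-m-1}\ll\delta^{-m-2}.\qquad∎$$

## 5. A moment bound

Let $\mathfrak B\subset Q$ be the ball of radius $\delta/2$ about $0$. Let $\xi$ be a random element of the dual space $Q^*$, with density proportional to $|\widehat{1_{\mathfrak B}}|^2$. Then
$$\mathbb E\,e^{\mathrm i\xi(q)}=\frac{\operatorname{vol}(\mathfrak B\cap(\mathfrak B+q))}{\operatorname{vol}\mathfrak B}.\tag{8}$$
This quantity lies in $[0,1]$ and vanishes for $\|q\|>\delta$. It is at least $2^{-\dim Q}$ for $\|q\|\le\delta/2$.

For a matrix $A$, write $\|A\|_p$ for its Schatten $p$-norm.

**Lemma 6.** *Let $H$ be a bounded random Hermitian matrix whose index set is partitioned into classes, with coordinate projections $P_a$. Let $\mathcal W$ be the sum of $\prod_iH(u_i,u_{i+1})$ over the cyclic $n$-tuples in which $u_i$ and $u_{i+2}$ lie in different classes for every $i$. Then*
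$$\mathbb E\|H\|_n^n\le2|\mathbb E\mathcal W|+2^{m(n+1)}\sum_a\mathbb E\|P_aH\|_n^n.$$

*Proof.* By inclusion–exclusion, $\operatorname{tr}H^n-\mathcal W$ is a signed sum of terms $T_S$ indexed by the nonempty sets $S\subset\mathbb Z/n$. The term $T_S$ is the sum over tuples in which $u_i$ and $u_{i+2}$ lie in the same class for all $i\in S$.

Keep one of these constraints. Express each of the others by the identity $1_{a=a'}=\mathbb E(\varepsilon_a\varepsilon_{a'})$, using its own independent family of random signs. Then $T_S$ is an average of expressions
$$\operatorname{tr}\Big(D_1\Big(\sum_aP_aHD_2HP_a\Big)D_3H\cdots D_nH\Big),$$
where the $D_j$ are diagonal unitary matrices. The inner sum is block diagonal, so Hölder's inequality for Schatten norms gives
$$|T_S|\le\Big(\sum_a\|P_aH\|_n^n\Big)^{1/m}\|H\|_n^{n-2}.$$
Put $\mathcal N=\mathbb E\|H\|_n^n$ and $\mathcal S=\sum_a\mathbb E\|P_aH\|_n^n$. Taking expectations and using Hölder's inequality again,
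$$\mathcal N\le|\mathbb E\mathcal W|+2^n\mathcal S^{1/m}\mathcal N^{1-1/m}.$$
One of the two terms on the right is at least $\mathcal N/2$, and the lemma follows. ∎

**Proposition 7.** *The matrix $A=\big(e^{\mathrm i\xi(B(x,y))}\big)_{x\in\mathcal X,\,y\in\mathcal Y}$ satisfies $\mathbb E\|A\|_n^n\ll_m\delta^{-m-4}$.*

*Proof.* Let $A_{I,J}$ be the submatrix with $x\in I$ and $y\in J$, and put $\mathcal N(I,J)=\mathbb E\|A_{I,J}\|_n^n$. Suppose that $|I||J|\ge\delta$.

Divide $I$ and $J$ into $k$ equal subintervals $I'$ and $J'$. Split $A_{I,J}$ into four matrices $A'$ according to the parities of the positions of $I'$ and $J'$. For each of them, apply Lemma 6 to
$$H=\begin{pmatrix}0&A'\\A'^*&0\end{pmatrix},$$
with the subintervals as classes.

Up to a cyclic shift, the tuples occurring in $\mathcal W$ are broad cycles, and each contributes $e^{\pm\mathrm i\xi(\Phi(u))}$. By (8) and Proposition 5, $\mathbb E\mathcal W\ll_m\delta^{-m-2}$. Passing to a submatrix does not increase Schatten norms, and $4^{n+1}2^{m(n+1)}=k/2$. Hence
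$$\mathcal N(I,J)\le O_m(\delta^{-m-2})+\frac k2\Big(\sum_{I'}\mathcal N(I',J)+\sum_{J'}\mathcal N(I,J')\Big).$$

Let $\mathcal N_j$ be the maximum of $\mathcal N(I,J)$ over pairs with $|I||J|=k^{-j}$. As long as $k^{-j}\ge\delta$, we have
$$\mathcal N_j\le O_m(\delta^{-m-2})+k^2\mathcal N_{j+1}.$$
Let $j_0$ be the largest such $j$. At level $j_0$ the matrices have at most $4|I||J|\delta^{-2}\le4k/\delta$ entries. Since $\|\cdot\|_n\le\|\cdot\|_2$, this gives $\mathcal N_{j_0}\le(4k/\delta)^m$. Iterating,
$$\mathcal N_0\ll_mk^{2j_0}\delta^{-m-2}\le\delta^{-m-4}.\qquad∎$$

## 6. Proof of Theorem 3

Constants may now depend on $m$ and on the compact subset of $\mathcal T_g$. We may assume that $L$ is large. Put $D=L/m$, and work in the disc model with origin $o$.

For $1\ne\alpha\in\Gamma$, put
$$\alpha^+=\frac{\alpha o}{|\alpha o|},\qquad\alpha^-=\frac{\alpha^{-1}o}{|\alpha^{-1}o|}.$$
The element $\alpha$ maps the ray from $o$ through $\alpha^{-1}o$ to the ray from $\alpha o$ through $o$. Hence $\alpha(\alpha^-)=-\alpha^+$.

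Let $W$ be the set of $\alpha\in\Gamma$ with $|d(o,\alpha o)-D|\le2\operatorname{diam}X+1$. Each arc of length $e^{-D}$ contains $\alpha^+$ for only $O(1)$ elements $\alpha\in W$, because the corresponding points $\alpha o$ lie in a set of bounded hyperbolic diameter. The same holds for $\alpha^-$. In particular, $|W|\ll e^D$.

**Cutting a geodesic.** Let $\gamma\in\Gamma$ represent a closed geodesic with $|\ell_\gamma-L|\le1$, and let $\zeta$ be its attracting fixed point. Take points $z_i$, $i\in\mathbb Z$, along its axis at spacing $\ell_\gamma/m$, so that $z_{i+m}=\gamma z_i$. Choose $\beta_i\in\Gamma$ with $d(\beta_io,z_i)\le\operatorname{diam}X$ and $\beta_{i+m}=\gamma\beta_i$. Put
$$\alpha_i=\beta_{i-1}^{-1}\beta_i\in W,\qquad x_i=\beta_i^{-1}\zeta.$$
Both sequences have period $m$, and $\alpha_ix_i=x_{i-1}$. Since $\alpha_1\cdots\alpha_m=\beta_0^{-1}\gamma\beta_0$, the tuple $(\alpha_1,\dots,\alpha_m)$ determines the closed geodesic.

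The image of the axis under $\beta_i^{-1}$ passes within $O(1)$ of $\alpha_i^{-1}o$, $o$ and $\alpha_{i+1}o$, in that order, and ends at $x_i$. Consequently there is a constant $c_0>0$ such that
$$|x_i-\alpha_{i+1}^+|\ll e^{-D},\qquad|\alpha_i^--\alpha_{i+1}^+|\ge c_0.\tag{9}$$

**The derivative of the length.** Let $c(\alpha,x)$ be the variation of $\log|(f_t\alpha f_t^{-1})'(f_tx)|$. By (4),
$$B^\circ(\alpha x,\alpha y)=B^\circ(x,y)+c(\alpha,x)+c(\alpha,y).$$
Taking $y=\alpha^-$ gives
$$-c(\alpha,x)=c(\alpha,\alpha^-)-B^\circ(\alpha x,-\alpha^+)+B^\circ(\alpha^-,x).$$
The length of a hyperbolic element is minus the logarithm of its derivative at its attracting fixed point. By the chain rule, $d\ell_\gamma=-\sum_{i=1}^mc(\alpha_i,x_i)$.

Put $a(\alpha)=c(\alpha,\alpha^-)-B^\circ(\alpha^+,-\alpha^+)$. Then (3) and (9) give
$$d\ell_\gamma=F(\alpha_1,\dots,\alpha_m)+O(Le^{-D}),\qquad F=\sum_{i=1}^m\big(a(\alpha_i)+B^\circ(\alpha_i^-,\alpha_{i+1}^+)\big).\tag{10}$$

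**Reduction to a matrix.** Partition $S^1$ into $O(1)$ equal arcs of length less than $c_0/4$. Call an ordered pair of arcs *separated* if their distance is at least $c_0/2$.

If the arcs are short enough in terms of $c_0$, then for each separated pair there is an orientation-preserving isometry $\iota:\mathbb D\to\mathbb H$ taking the first arc into $[0,1)$ and the second into $[2,3)$. Indeed, send the midpoint of the appropriate complementary arc to $\infty$, then apply an affine map. We have $|\iota'|\asymp1$ on both arcs.

Call $(\alpha,\alpha')\in W^2$ *admissible* if the arcs containing $\alpha^-$ and $\alpha'^+$ are separated. Call an $m$-tuple admissible if all its cyclically consecutive pairs are. By (9), the tuples constructed above are admissible.

Let $\delta=C_2Le^{-D}$, with $C_2$ large. By (10), the number $\mathcal P$ of pairs in Theorem 3 is at most the number of pairs of admissible tuples whose values of $F$ differ by at most $\delta/2$ in norm.

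With $\xi$ as in (8), define the $W\times W$ matrices
$$\mathbf D=\operatorname{diag}\big(e^{\mathrm i\xi(a(\alpha))}\big),\qquad\mathbf B(\alpha,\alpha')=1_{(\alpha,\alpha')\text{ admissible}}\;e^{\mathrm i\xi(B^\circ(\alpha^-,\alpha'^+))}.$$
The trace of $(\mathbf{DB})^m$ is the sum of $e^{\mathrm i\xi(F)}$ over all admissible tuples. By the positivity and the lower bound in (8), followed by Hölder's inequality,
$$\mathcal P\ll\mathbb E\,\big|\operatorname{tr}\big((\mathbf{DB})^m\big)\big|^2\le\mathbb E\|\mathbf B\|_m^{2m}\le|W|\;\mathbb E\|\mathbf B\|_n^n.$$

Consider the block of $\mathbf B$ belonging to one separated pair of arcs. Its rows can be divided into $O(L)$ families, in each of which the points $\iota\alpha^-$ are $\delta$-separated. The same is true of its columns and the points $\iota\alpha'^+$.

By (5), each of the resulting $O(L^2)$ submatrices is a matrix as in Proposition 7, multiplied on both sides by diagonal unitary matrices. Therefore
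$$\mathcal P\ll e^DL^{2n}\delta^{-m-4}\ll L^{2n}e^{(m+5)D}\ll e^{(1+6/m)L}.\qquad∎$$

## 7. Proofs of Theorem 1 and Corollary 2

Since $\Psi_X(x)\ll_X x$, we may assume that $R$ exceeds any given absolute constant, by enlarging $C$. Put $m=\lfloor(R/2C_0)^{1/4}\rfloor$. We may then assume that $m\ge20$ and $e^{-m^2}\le1/(2R)$.

Let $X_0$ be $R$-tame. All surfaces near $X_0$ are $2$-bi-Lipschitz to it, so they satisfy (H$_m$). We prove the exponent $1/2+9/m$ almost everywhere in a neighbourhood of $X_0$. This suffices, because countably many such neighbourhoods cover the $R$-tame locus.

The fundamental group has only countably many finite quotients. By linearity, we may therefore fix a single $\varphi\ge0$. The function $M_X(x;\varphi)$ is then real, since $\rho$ and $\bar\rho$ have the same spectrum.

Take real-analytic coordinates $\tau\in\mathbb R^{6g-6}$ centred at $X_0$. On a small closed ball $U$ about $0$ we have, uniformly in $\gamma$,
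$$\ell_\gamma(\tau)\asymp\ell_\gamma(0),\qquad\partial^\beta\ell_\gamma(\tau)\ll_\beta\ell_\gamma(0)\quad\text{for each multi-index }\beta.\tag{11}$$
To see this, extend the holonomy representation holomorphically to small complex $\tau$. Representations near a cocompact Fuchsian one are quasi-Fuchsian [Ma], so every nontrivial element remains loxodromic. Thus all the $\ell_\gamma$ extend to one complex ball as holomorphic functions with positive real part. The Schwarz lemma and Cauchy's estimates give (11).

Fix $w\in C_c^\infty(-1,1)$ with $w\ge0$ and $\sum_{L\in\mathbb Z}w(u-L)=1$. For integers $L\ge2$, put
$$A_L(t)=\sum_\gamma\varphi(\gamma)\Lambda(\gamma)w(\ell_\gamma-L)e^{\mathrm it\ell_\gamma},\qquad E_L(t)=A_L(t)-\int w(u-L)e^{\mathrm itu}\,dM_X(e^u;\varphi).$$
Both depend on $\tau$. Set $T_0=e^{3L/m}$.

### Low frequencies

Let $\rho$ be a finite-dimensional unitary representation, with twisted eigenvalues $1/4+r_j^2$. For even $f\in C_c^\infty(\mathbb R)$ and $h(r)=\int f(u)e^{\mathrm iru}du$, the Selberg trace formula [He] states that
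$$\sum_jh(r_j)=(g-1)\dim\rho\int_{\mathbb R}rh(r)\tanh(\pi r)\,dr+\sum_\gamma\frac{\operatorname{tr}\rho(\gamma)\,\Lambda(\gamma)f(\ell_\gamma)}{2\sinh(\ell_\gamma/2)}.$$
Take $f(u)=2\sinh(|u|/2)\,w(|u|-L)\,e^{\mathrm it|u|}$.

For real $r$, three integrations by parts give $h(r)\ll e^{L/2}(1+|t|)^3(1+|r|)^{-3}$. By Weyl's law, the real $r_j$ and the integral together contribute $O(e^{L/2}(1+|t|)^3)$.

An eigenvalue $s_j(1-s_j)<1/4$ contributes $\int w(u-L)e^{\mathrm itu}e^{s_ju}du+O(e^{L/2})$. Expanding $\varphi$ in characters, we obtain for every $X$
$$E_L(t)\ll_{X,\varphi}e^{L/2}(1+|t|)^3.\tag{12}$$

### High frequencies

Let $\chi\ge0$ be smooth, supported in the interior of $U$, and equal to $1$ near $0$. We claim that
$$\int\chi(\tau)|A_L(t)|^2\,d\tau\ll e^{(1+7/m)L}\qquad(|t|\ge T_0).\tag{13}$$

Expand the square. By (11), only $e^{O(L)}$ pairs $(\gamma,\gamma')$ occur. Each gives an oscillatory integral with phase $tP$, where $P=\ell_\gamma-\ell_{\gamma'}$. Each derivative of $P$ or of the amplitude is bounded by a power of $L$.

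Put $\delta_0=e^{-L/m}$. Using a smooth cutoff in $\nabla P/\delta_0$, split each integral into a part where $|\nabla P|\le2\delta_0$ and a part where $|\nabla P|\ge\delta_0$.

In the second part, integrate by parts $N$ times using the operator $(\mathrm it|\nabla P|^2)^{-1}\nabla P\cdot\nabla$. This gives the bound
$$O_N\big(L^{O(N)}(|t|\delta_0^2)^{-N}\big)=O_N\big(L^{O(N)}e^{-NL/m}\big).$$
For $N$ large, the sum of these parts over all pairs is $O(1)$.

In the first part, take absolute values and sum over pairs at each fixed $\tau$. The Euclidean norm and $\|\cdot\|$ are comparable over $U$. So for large $L$, Theorem 3 bounds the total by $O(L^2e^{(1+6/m)L})$. This proves (13).

Now put
$$G_L(\tau)=\int_{T_0\le|t|\le e^L}|A_L(t)|\,\frac{dt}{|t|}.$$
By Cauchy–Schwarz and (13), $\int\chi G_L^2\ll L^2e^{(1+7/m)L}$. So the set where $\chi=1$ and $G_L>e^{(1/2+4/m)L}$ has measure $O(L^2e^{-L/m})$. By the Borel–Cantelli lemma, almost every $\tau$ near $0$ satisfies
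$$G_L(\tau)\ll_\tau e^{(1/2+4/m)L}\qquad\text{for all }L.$$

Fix such a $\tau$. The integral against $dM_X$ in the definition of $E_L(t)$ is $O(e^L|t|^{-m})$, which is negligible for $|t|\ge T_0$. Using (12) for $|t|\le T_0$, we conclude that
$$\int_{|t|\le e^L}\frac{|E_L(t)|}{1+|t|}\,dt\ll e^{(1/2+9/m)L}.\tag{14}$$

### The sharp cutoff

Let $I\subset[L-1,L+1]$ be an interval. The Beurling–Selberg construction [Mo, Chapter 1] gives continuous integrable functions $F_-\le1_I\le F_+$ with $\int(F_+-F_-)\ll e^{-L}$ and with Fourier transforms supported in $[-e^L,e^L]$. In particular, $\widehat{F_\pm}(t)\ll(1+|t|)^{-1}$.

The measure $w(u-L)\,d\Psi_X(e^u;\varphi)$ is positive. The measure $w(u-L)\,dM_X(e^u;\varphi)$ has density $O(e^L)$. Integrating $F_\pm$ against both measures and using (14) gives
$$\int_Iw(u-L)\,d(\Psi_X-M_X)(e^u;\varphi)\ll1+e^{(1/2+9/m)L}.$$
Take $I=[L-1,L+1]\cap(-\infty,\log x]$ and sum over $2\le L\le\log x+1$. Smaller values of $L$ contribute $O(1)$. Hence
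$$\Psi_X(x;\varphi)-M_X(x;\varphi)\ll x^{1/2+9/m}.$$
Since $m\asymp R^{1/4}$, this proves Theorem 1. ∎

### Proof of Corollary 2

Each of the following holds with Weil–Petersson probability tending to $1$.

* The systole is at least $5/\log g$. Indeed, by Mirzakhani [Mi], the probability that it is less than a small $\eta$ is $O(\eta^2)$, uniformly in $g$.
* At each point, the loops of length at most $\frac15\log g$ generate a cyclic group. Indeed, Monk and Thomas [MT] show that $X$ is $\frac12\log g$-tangle-free with probability tending to $1$. They also show that, on a $T$-tangle-free surface, every based loop of length less than $T/2$ is homotopic to a power of the shortest geodesic loop at its base point.
* We have $\lambda_1\ge\frac14-O(g^{-c})$ for an absolute $c>0$, by Hide, Macera and Thomas [HMT]. This sharpens the theorem of Anantharaman and Monk [AM].

The first two statements say that $X$ is $\frac15\log g$-tame. The third gives $M_X(x)=x+O_X(x^{1/2+O(g^{-c/2})})$. Weil–Petersson measure lies in the Lebesgue class, so Theorem 1 with $\varphi=1$ completes the proof. ∎
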